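\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\V}{\mathcal{V}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\one}{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[A resonance-free region for triangles with a cusp]
{A resonance-free region near the critical line for almost every
hyperbolic triangle with a cusp}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58J50, Secondary 35P25, 11F72}

\begin{abstract}
We prove that on almost every hyperbolic triangle with one cusp, the
resolvent of the Neumann Laplacian continues analytically to a region
$\{\re s>\frac12-e^{-C|s|^A},\ |\im s|>1\}$. The same holds for almost
every convex polygon with one ideal vertex. In the Phillips--Sarnak
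family through the modular triangle, the exceptional parameters form
a set of Hausdorff dimension zero.
\end{abstract}
\maketitle

\section{Introduction}

In this note we bound from below the distance between the resonances
and the critical line on generic hyperbolic polygons with one cusp.

We work in the half-plane $\{y>0\}$ with the metric
$y^{-2}(dx^2+dy^2)$. Given a real Lipschitz function $\psi$ on $[0,1]$,
let $I_\psi$ be the interval of those $t>0$ for which $t^2\psi<1$. For
$t\in I_\psi$ set
\[
X_t=X_t(\psi):=\{0<x<t,\ y>\sqrt{1-t^2\psi(x/t)}\}.
\]
This domain has finite area and one cusp, and every convex polygon with
exactly one ideal vertex is isometric to a domain of this form. The
basic example is $\psi(\xi)=\xi^2$, which gives the right triangle
\begin{equation}\label{PS}
\{0<x<t,\ x^2+y^2>1\},\qquad 0<t<1.
\end{equation}
It is half a fundamental domain of a Hecke group when $t=\cos(\pi/q)$,
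and of the modular group when $t=\frac12$.

Let $\Delta$ be the non-negative Neumann Laplacian on $X_t$, whose
essential spectrum is $[\frac14,\infty)$, and let $\chi_Y$ be the
indicator function of $\{y<Y\}$. The truncated resolvent
\[
\chi_YR(s)\chi_Y:=\chi_Y(\Delta-s(1-s))^{-1}\chi_Y
\]
continues meromorphically from $\{\re s>\frac12\}$ to $\mathbb C$. Its
poles are the \textsl{resonances}. Embedded eigenvalues give resonances
on the critical line $\{\re s=\frac12\}$.

In infinite volume, resonances approach the continuous spectrum at most
exponentially fast. This is due to Burq \cite{Bu} for obstacles, to
Vodev \cite{V} for certain surfaces, and to Guillarmou \cite{G}, using
the estimates of Cardoso and Vodev \cite{CV}, for asymptotically
hyperbolic manifolds. In finite area only one Fourier mode escapes to
infinity, and no such statement holds in general: by Selberg \cite{Se},
the triangle \eqref{PS} with $t=\frac12$ has infinitely many embedded
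eigenvalues. Colin de Verdi\`ere \cite{CdV} showed that generic
perturbations of the metric destroy such eigenvalues. Phillips and
Sarnak \cite{PS1,PS2} conjectured that generic deformations of constant
curvature do so too, and they proposed \eqref{PS} as a model problem.
After work of Wolpert \cite{W} and Judge \cite{J} under multiplicity
assumptions, Hillairet and Judge \cite{HJ} proved that \eqref{PS} has no
non-constant eigenfunction for all but countably many $t$. They deduced
the same for almost every triangle with one cusp.

These results move the poles off the line but do not say how far. The
resonance-free regions of Bonthonneau \cite{Bo} for manifolds with cusps
lie away from the line. For the modular group, a region next to the line
free of poles of the scattering coefficient comes from the theory of the
Riemann zeta function. As far as we know, no quantitative
resonance-free region next to the line was available for any
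non-arithmetic polygon. We prove the following.

\begin{theo}\label{main}
Assume that for some $c>0$ and $b\ge1$
\begin{equation}\label{hyp}
\Big|\int_0^1\psi(\xi)\cos(k\pi\xi)\,d\xi\Big|\ge c\,k^{-b},
\qquad k=1,2,\dots,
\end{equation}
and set $A:=200(b+3)$. Then for all $t\in I_\psi$ outside a set of zero
logarithmic capacity, hence of Hausdorff dimension zero, the Neumann
Laplacian on $X_t$ has no eigenvalue in $[\frac14,\infty)$, and for each
$Y$ there is $C>0$ such that $\chi_YR(s)\chi_Y$ continues analytically to
\[
\{s\in\mathbb C;\ |\im s|>1,\ \re s>\tfrac12-e^{-C|s|^A}\}.
\]
Its norm on $L^2(X_t)$ is at most $e^{C|s|^A}$ when $|\im s|>1$ and
$|\re s-\frac12|<e^{-C|s|^A}$.
\end{theo}

The proof compares two operators with discrete spectrum, obtained by
cutting off the zero mode in the cusp with a Dirichlet or a Neumann
condition. A lower bound for the distance between their spectra gives a
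bound for the resolvent on the critical line, and a Neumann series
carries this bound across the line, as in \cite{V,G}.

To separate the spectra we use the limit $t\to0$ and the rescaled energy
$t^2\la$, which are taken from \cite{HJ}, but we let $t$ be complex. For
small non-real $t$, at most one Fourier mode can be resonant at a given
energy. By \eqref{hyp} this mode radiates into the cusp, so the spectra
are separated there. We then return to real $t$ by integrating the
logarithm of the Dirichlet determinant over the complex curve of Neumann
eigenvalues. The test function in this step is a barrier which keeps
$t^2\la$ bounded along the way. The argument is related to the separation
of eigenvalues by resultants and Cartan's estimate due to Goldstein and
Schlag \cite{GS}. The barrier replaces local resultants, and it limits
the loss in the exponent to a power of the energy.

For polygons, the condition \eqref{hyp} can be checked directly.

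\begin{theo}\label{poly}
\textup{(i)} Let $\alpha\ne-\frac12$. For all admissible $t$ outside a
set of zero logarithmic capacity, the conclusion of Theorem \ref{main}
holds with $A=1000$ on the triangle
$\{\alpha t<x<(\alpha+1)t,\ x^2+y^2>1\}$. In particular it holds for
almost every triangle with one cusp.

\textup{(ii)} For each number of sides, it holds with $A=1400$ for
Lebesgue almost every convex hyperbolic polygon with exactly one ideal
vertex.
\end{theo}

The family \eqref{PS} is the case $\alpha=0$, and Selberg's theorem shows
that its exceptional set is not empty. The value $\alpha=-\frac12$ must
be excluded, because the odd functions on an isosceles triangle give
infinitely many embedded eigenvalues. We do not use the theorem of
\cite{HJ}, and we make no assumption on multiplicities. On the other
hand, we have not tried to optimize $A$, and we do not know whether the
exponent $1$ of the infinite volume theory can be reached. Our results
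say nothing about a prescribed Hecke triangle, nor about deformations in
Teichm\"uller space.

Section 2 recalls the truncation of Lax and Phillips and reduces the
problem to the separation of two spectra. Section 3 studies the
truncated operators for complex $t$. Section 4 constructs the barrier
and proves the theorems.

\section{Lax--Phillips truncation}

Adding a constant $c_0>0$ to $\psi$ does not affect \eqref{hyp}. The
dilation of ratio $(1+c_0t^2)^{-1/2}$ maps $X_t(\psi)$ isometrically onto
$X_{t'}(\psi+c_0)$, where $t'=t(1+c_0t^2)^{-1/2}$. We may therefore
assume in the proof of Theorem \ref{main} that $\psi\ge1$. Then
$X_t\supset(0,t)\times[1,\infty)$. Put
\[
q(u,w):=\frac1t\int_{X_t}\nabla u\cdot\nabla\bar w\,dxdy,\qquad
m(u,w):=\frac1t\int_{X_t}u\bar w\,\frac{dxdy}{y^2},
\]
and let $u_0(y):=t^{-1}\int_0^tu\,dx$ be the zero mode, for $y\ge1$.

Following \cite{LP,CdV}, let $\mathcal H$ be the space of
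$u\in L^2(X_t)$ with $u_0=0$ for $y>2$, and let $\Pi$ be the orthogonal
projector on it. Let $\V_D$ be the space of $u\in\mathcal H$ with
$\nabla u\in L^2(dxdy)$, and set $\V_N:=\V_D\oplus\mathbb C\one$. Here
$\one$ is the indicator function of $\{y<2\}$, and its derivatives are
counted as zero. We write $u_0(2)$ and $u_0'(2)$ for limits from below.

The form $q$ on $\V_D$ and on $\V_N$ defines self-adjoint operators
$\Delta_t^D$ and $\Delta^N_t$ on $\mathcal H$. Their spectra are
discrete, with $O(\la\log\la)$ eigenvalues below $\la$. Indeed, the
min-max principle reduces this to a half-strip, where the variables
separate: there are $O(\sqrt\la)$ relevant modes, each with
$O(\sqrt\la\log\la)$ eigenvalues. For $\La\ge1$ define
\[
d_\La(t):=\min\Big(1,\ \operatorname{dist}
\big(\sigma(\Delta^N_t)\cap[0,\La],\ \sigma(\Delta^D_t)\big)\Big).
\]

\begin{prop}\label{reduction}
Fix $t\in I_\psi$ and suppose that $d_\La(t)\ge e^{-C\La^{A/2}}$ for all
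$\La\ge1$. Then the conclusion of Theorem \ref{main} holds on $X_t$.
\end{prop}
\textsl{Proof}: an eigenfunction of $\Delta$ with eigenvalue
$\la\ge\frac14$ has $u_0=0$, since $-y^2u_0''=\la u_0$ has no other
solution in $L^2(y^{-2}dy)$. It is then an eigenfunction of both
$\Delta^N_t$ and $\Delta^D_t$, which is impossible as $d_\La>0$.

If $\re s>\frac12$ and $f\in\mathcal H$, the zero mode of $R(s)f$ is a
multiple of $y^{1-s}$ for $y>2$. Hence
$\Pi R(s)\Pi=\mathcal Q(s)^{-1}$, where $\mathcal Q(s):\V_N\to\V_N^*$ is
the operator of the form
\[
q(u,w)-s(1-s)m(u,w)-\tfrac12(1-s)\,u_0(2)\overline{w_0(2)}.
\]
This operator is Fredholm of index zero, polynomial in $s$, and
invertible for large real $s$. Its inverse is thus meromorphic in
$\mathbb C$.

Let $s_0=\frac12+iT$ with $|T|\ge1$, and put $\la=\frac14+T^2$ and
$d=d_{\la+1}(t)$. Suppose that $\mathcal Q(s_0)u=F$. We use the norm
$(q+m)^{1/2}$ on $\V_N$ and the dual norm for $F$. Pairing with $u$ and
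taking the imaginary part gives
\[
|u_0(2)|^2\le2\|F\|\,\|u\|.
\]
The point $\la$ is at distance at least $d/2$ from one of the two
spectra. So $q-\la m$ has an inverse of norm at most $C\la/d$, either on
$\V_N$ or on $\V_D$. We apply it to $u$ in the first case and to
$u-u_0(2)\one$ in the second. In both cases
\[
\|u\|\le C\la^2d^{-1}\big(\|F\|+|u_0(2)|\big),
\]
and therefore
$\|\mathcal Q(s_0)^{-1}\|\le C\la^4d^{-2}\le e^{C|T|^A}$. For
$|s-s_0|\le1$ we have
$\|\mathcal Q(s)-\mathcal Q(s_0)\|\le C|T|\,|s-s_0|$. The Neumann series
then extends the bound to $|s-s_0|\le e^{-C|T|^A}$, with a larger $C$.

It remains to replace $\Pi$ by $\chi_Y$, where we may take $Y>2$. For $f$
supported in $\{y\le Y\}$, let $g(y)$ solve
$-y^2g''-s(1-s)g=(1-\Pi)f$ on $[1,\infty)$ with $g=0$ for $y\ge Y$. Let
$\beta(y)$ be smooth, equal to $0$ near $y\le1$ and to $1$ for $y\ge2$.
Then
\[
R(s)f=\beta g+R(s)\tilde f,\qquad
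\tilde f:=f-(\Delta-s(1-s))\beta g\in\mathcal H,
\]
and $R(s)\tilde f$ is $u:=\mathcal Q(s)^{-1}\tilde f$ with its zero mode
continued by $u_0(2)(y/2)^{1-s}$ for $y>2$. These operations are
holomorphic in $s$ and polynomially bounded on $\{y\le Y\}$ when $\re s$
is bounded. \qed

\section{Two complex deformations}

Fix $t_0\in I_\psi$. From now on, constants may depend on $\psi$ and
$t_0$, but not on $t$ or $\La$. The lower boundary of $X_t$ is
$y=1-t^2p(x/t)$, where
\[
p=p_t(\xi):=\frac{\psi(\xi)}{1+\sqrt{1-t^2\psi(\xi)}}
=\frac{\psi(\xi)}2+O(t^2).
\]
This is a holomorphic function of $t^2$ for $|t|<\sup I_\psi$, with
values in the Lipschitz functions of $\xi$.

We parametrize $X_t$ by $S:=(0,1)_\xi\times(0,\infty)_v$, setting
$x=t\xi$ and $y=y(\xi,v)$, with $y=v$ for $v\ge2$. With
$D:=\partial_\xi-(y_\xi/y_v)\partial_v$, the forms $q$ and $m$ become
\begin{equation}\label{forms}
\int_S\big(t^{-2}Du\,D\bar w+y_v^{-2}u_v\bar w_v\big)y_v\,d\xi dv,
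\qquad \int_Su\bar w\,y^{-2}y_v\,d\xi dv .
\end{equation}
The spaces $\V_D$ and $\V_N$ become independent of $t$, and we give them
the norm $\|u\|^2=\int_S|u_\xi|^2+|u_v|^2+(1+v)^{-2}|u|^2$. We shall make
two choices of $y(\xi,v)$. For each of them \eqref{forms} is holomorphic
in $t$.

The first choice is
\[
y=1+\tfrac v2-t^2p\,(1-\tfrac v2),\qquad 0<v\le2,
\]
and we denote the corresponding forms \eqref{forms} by $q_t$ and $m_t$.

\begin{lem}\label{sector}
There is $B>0$ with the following property. Set $\tau:=te^{Bt}$, so that
$\arg\tau=\arg t+B\im t$, and
\[
\mathcal U:=\{0<\re t<t_0,\ |\arg t|+B|\im t|<\pi/8\}.
\]
For $t\in\mathcal U$ and $u\in\V_N$ we have
$\re(q_t+m_t)(u,u)\ge c\|u\|^2$. If moreover $u\ne0$ and
$(q_t+m_t)(u,u)=z\,m_t(u,u)$, then
\begin{equation}\label{argz}
|\arg z|\le2|\arg\tau|.
\end{equation}
\end{lem}
\textsl{Proof}: fix $t_1\in I_\psi$ with $t_1>t_0$. If $B$ is large,
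$\mathcal U$ lies in the disc $|t|\le t_1$. There $|t^2p|\le1-c$, so
$\re y$ and $\re y_v$ are bounded below. By symmetry, let
$\phi:=\arg t\ge0$. The functions $y$, $y_v$, $y_\xi$ differ by
$O(|t|^2\phi)$ from their values at the real parameter $|t|$.

Write $(q_{|t|}+m_{|t|})(u,u)=a_1+a_2$, where $a_1$ is the term containing
$|t|^{-2}|Du|^2$. Then $a_1+a_2\ge c\|u\|^2$. Replacing $|t|$ by $t$ in
$D$ creates a cross term of size
$O(\phi)\|Du\|_{L^2}\|u_v\|_{L^2}=O(|t|\phi)(a_1+a_2)$. Hence
\begin{align*}
(q_t+m_t)(u,u)&=e^{-2i\phi}a_1+a_2+O(|t|\phi)(a_1+a_2),\\
m_t(u,u)&=m_{|t|}(u,u)\,(1+O(|t|\phi)),
\end{align*}
with constants independent of $B$. On $\mathcal U$ we have
$|t|\phi\le2\im t\le\pi/(4B)$, so the errors are small when $B$ is large.
This gives the coercivity. It also gives
$|\arg z|\le2\phi+C\im t$, which implies \eqref{argz} if $2B\ge C$. \qed

\medskip
For $t\in\mathcal U$ and $\bullet\in\{D,N\}$, define $K^\bullet_t$ on
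$\V_\bullet$ by $(q_t+m_t)(K^\bullet_tu,w)=m_t(u,w)$ for all
$w\in\V_\bullet$. It is holomorphic in $t$. By the eigenvalue count of
Section 2, the inclusion of $\V_N$ in $L^2(S,(1+v)^{-2})$ belongs to the
Schatten class of order $4$. Together with Lemma \ref{sector}, this shows
that $K^\bullet_t$ is Hilbert--Schmidt, uniformly in $t$. The regularized
determinant (see \cite{Si})
\[
f_\bullet(t,z):={\det}_2(1-zK^\bullet_t)=\prod_j(1-z/z_j)e^{z/z_j}
\]
is thus holomorphic on $\mathcal U\times\mathbb C$, and
$\sum_j|z_j|^{-2}\le C$. For real $t$, the numbers $z_j-1$ are the
eigenvalues of $\Delta^\bullet_t$.

Let $\Gamma\ge2$. There are at most $C\Gamma^2$ zeros with
$|z_j|<2\Gamma$. Let $\delta(t,z)$ be the minimum of $1$ and of the
distance from $z$ to the zeros of $f_D(t,\cdot)$. Then, for
$|z|\le\Gamma$,
\begin{equation}\label{detbound}
-C\Gamma^2\log\frac{\Gamma}{\delta(t,z)}\le\log|f_D(t,z)|
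\le\log\delta(t,z)+C_1\Gamma^2 .
\end{equation}
For the upper bound, single out the nearest zero and use
$|(1-x)e^x|\le e^{|x|^2/2}$ for the other factors. For the lower bound,
use $|1-z/z_j|\ge\delta/(2\Gamma)$ when $|z_j|<2\Gamma$, and
$|(1-x)e^x|\ge e^{-|x|^2}$ for $|x|\le\frac12$ otherwise.

\medskip
The second choice is suited to small $t$:
\[
y=1-t^2p\,(1-v)\quad\text{for }v\le1,\qquad y=v\quad\text{for }v\ge1.
\]
In $\{v<1\}$ we now have
$D=\partial_\xi+(1-v)p^{-1}p_\xi\,\partial_v$, and the forms \eqref{forms}
are
\[
\tilde q_t=q^-+\int_{v>1}(t^{-2}u_\xi\bar w_\xi+u_v\bar w_v),\qquad
\tilde m_t=t^2m^-+\int_{v>1}v^{-2}u\bar w,
\]
\[
q^-(u,w):=\int_{v<1}\big(p\,Du\,D\bar w+t^{-2}p^{-1}u_v\bar w_v\big),
\qquad m^-(u,w):=\int_{v<1}p\,y^{-2}u\bar w .
\]
Let $\|\cdot\|_-$ be the $L^2$ norm on $\{v<1\}$. Recall that
$p=\frac\psi2+O(t^2)$ and $\psi\ge1$. In a small sector
$\{|t|<\epsilon,\ |\arg t|<\frac\pi{10}\}\subset\mathcal U$ we therefore
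have
\begin{equation}\label{coer}
\re q^-(u,u)\ge c\big(\|u_\xi\|_-^2+|t|^{-2}\|u_v\|_-^2\big),
\end{equation}
and $\tilde q_t+\tilde m_t$ is coercive, locally uniformly in $t$. The
second choice thus also defines two holomorphic determinants. They equal
$f_D$ and $f_N$ for real $t$, hence in the whole sector. So, in this
sector, $f_\bullet(t,\la+1)=0$ if and only if
$\tilde q_t(u,\cdot)=\la\tilde m_t(u,\cdot)$ on $\V_\bullet$ for some
non-zero $u\in\V_\bullet$.

In the rest of this section, $\La$ is large and
\begin{equation}\label{good}
|t|\le\La^{-3b-8},\qquad \frac\pi{32}\le\arg t\le\frac\pi{12},\qquad
L:=\La^{b+2}.
\end{equation}
The next lemma is the place where $t$ must be non-real.

\begin{lem}\label{onemode}
Let $|E|\le\La$, and let $W\ne0$ solve $t^2W''=(\pi^2-Er^{-2})W$ on
$(0,\infty)_r$, with $W\in H^1(1,\infty)$. Then at most one integer
$k\in[1,\sqrt\La]$ satisfies
\begin{equation}\label{res}
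|W'(k)|\le L|W(k)|.
\end{equation}
\end{lem}
\textsl{Proof}: set $Q(r):=t^{-2}(\pi^2-Er^{-2})$ and $\ell:=L|t|$. We
first show that \eqref{res}, which forces $W(k)\ne0$, implies
\begin{equation}\label{mass}
\int_0^\ell\sigma\,|W(k\pm\sigma)|^2d\sigma\ge c\,\ell^2|W(k)|^2
\end{equation}
for both signs. Write $Q(k)=\kappa^2$ with $\re\kappa\ge0$. Then
\begin{multline*}
W(k+\sigma)=W(k)\cosh\kappa\sigma+W'(k)\frac{\sinh\kappa\sigma}\kappa\\
+\int_0^\sigma\frac{\sinh\kappa(\sigma-\sigma')}\kappa
\big(Q(k+\sigma')-Q(k)\big)W(k+\sigma')\,d\sigma'.
\end{multline*}
We have $|\kappa^{-1}\sinh\kappa\sigma|\le|\sigma|e^{|\sigma|\re\kappa}$,
and $|Q'|\le C\La|t|^{-2}$ for $r\ge\frac12$. By \eqref{good}, both
$L\ell$ and $\La|t|^{-2}\ell^3$ are at most $\La^{-1}$. It follows that
\[
\Big|\frac{W(k+\sigma)}{W(k)}-\cosh\kappa\sigma\Big|
\le C\La^{-1}e^{|\sigma|\re\kappa},\qquad|\sigma|\le\ell .
\]
If $|\sigma|\re\kappa\ge1$, then
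$|\cosh\kappa\sigma|\ge\frac25e^{|\sigma|\re\kappa}$. Otherwise we use
$\cosh2\kappa\sigma=2\cosh^2\kappa\sigma-1$, which shows that
$\cosh\kappa\sigma$ or $\cosh2\kappa\sigma$ has modulus at least
$\frac12$. So for each $|\sigma|\le\ell/2$, one of $|W(k+\sigma)|$ and
$|W(k+2\sigma)|$ is at least $\frac14|W(k)|$. This proves \eqref{mass}.

Now write $-|t|^2\im Q(r)=\gamma(r)=\gamma_0-\gamma_1r^{-2}$, where
$\gamma_1\in\mathbb R$ and $\gamma_0=\pi^2\sin(2\arg t)\ge c$. Since $W$
and $W'$ tend to zero at infinity,
\[
F(r):=\im(\bar WW')(r)=|t|^{-2}\int_r^\infty\gamma|W|^2 .
\]
Suppose that $j<k$ both satisfy \eqref{res}. Then
$|F(j)|\le L|W(j)|^2$ and $|F(k)|\le L|W(k)|^2$.

If $\gamma(k)\ge0$, then $\gamma(r)\ge\gamma_0(1-k^2/r^2)$ for $r\ge k$.
By \eqref{mass},
\[
F(k)\ge c\,k^{-1}|t|^{-2}\ell^2|W(k)|^2\ge cL^2\La^{-1/2}|W(k)|^2 .
\]
If $\gamma(k)<0$, then $-\gamma(r)\ge\gamma_0(k-r)/k$ for $r\le k$. We
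apply \eqref{mass} to the right of $j$ and to the left of $k$, and get
\[
F(k)-F(j)\ge cL^2\La^{-1/2}\big(|W(j)|^2+|W(k)|^2\big).
\]
Both inequalities are impossible, because $L\La^{-1/2}$ is large. \qed

\begin{prop}\label{thin}
Assume \eqref{hyp} and \eqref{good}. If
$f_N(t,\la+1)=f_D(t,\la'+1)=0$ with $|t^2\la|\le\La$ and
$|t^2\la'|\le\La$, then $|\la-\la'|\ge e^{-|t|^{-2}}$.
\end{prop}
\textsl{Proof}: let $|E|\le\La$, and let $u\in\V_N$ satisfy
$\tilde q_t(u,w)=t^{-2}E\,\tilde m_t(u,w)$ for all $w\in\V_D$. We shall
prove that
\begin{equation}\label{obs}
\|u\|_{L^2(S)}\le e^{C\La/|t|}\big(|u_0(2)|+|u_0'(2)|\big).
\end{equation}
Put $e_0=1$ and $e_k=\sqrt2\cos(k\pi\xi)$, and expand
$u=\sum u_k(v)e_k$ for $v\ge1$. Then
\begin{equation}\label{ode}
t^2u_k''=(\pi^2k^2-Ev^{-2})u_k .
\end{equation}
This holds on $(1,2)$ for $k=0$, and on $(1,\infty)$ for $k\ge1$, with
$u_k\in H^1(1,\infty)$. Testing the equation against $e_k$ times a
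cut-off in $v$ equal to $1$ for $v\le1$, we obtain
\begin{equation}\label{bc}
u_k'(1)=q^-(u,e_k)-E\,m^-(u,e_k).
\end{equation}
If $k\ge1$, $v_0\ge1$ and $|E|\le k^2v_0^2$, integration by parts in
\eqref{ode} gives
\begin{equation}\label{evan}
-\re(\bar u_ku_k')(v_0)\ge
\int_{v_0}^\infty\big(|u_k'|^2+k^2|t|^{-2}|u_k|^2\big)
\ge|t|^{-1}|u_k(v_0)|^2 .
\end{equation}

We first estimate the high modes. Set
\[
J:=\lfloor\sqrt\La\rfloor,\qquad
\varphi:=\sum_{k\le J}u_k(1)e_k,\qquad n:=\|\varphi\|_{L^2(0,1)}.
\]
Define $w\in\V_D$ by $w=u-\varphi$ for $v\le1$ and
$w=\sum_{k>J}u_ke_k$ for $v\ge1$, and put
\[
\mathcal E:=\|w_\xi\|_-^2+|t|^{-2}\|w_v\|_-^2
+\sum_{k>J}\int_1^\infty\big(|u_k'|^2+k^2|t|^{-2}|u_k|^2\big).
\]
By \eqref{evan},
$\|w\|_-^2\le C(\|w(\cdot,1)\|_{L^2}^2+\|w_v\|_-^2)\le C|t|\mathcal E$.
We test the equation against $w$ and take the real part. Using
\eqref{coer} and \eqref{evan}, we find
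\begin{align*}
c\,\mathcal E&\le|q^-(\varphi,w)|+C\La(n+\|w\|_-)\|w\|_-\\
&\le C\big(J+\La|t|^{1/2}\big)n\,\mathcal E^{1/2}+C\La|t|\mathcal E .
\end{align*}
Consequently
\begin{equation}\label{high}
\mathcal E\le C\La n^2,\qquad\|w\|_-\le C(\La|t|)^{1/2}n .
\end{equation}
In particular $\|Du\|_-\le C\La^{1/2}n$ and $\|u\|_-\le Cn$. Since
$q^-(u,1)=0$, the identity \eqref{bc} now yields
\begin{gather}
|u_k'(1)|\le C\La n,\qquad 0\le k\le J,\label{low}\\
u_0'(1)=-E\Big(\frac12\int_0^1\psi\varphi\,d\xi
+O\big((\La|t|)^{1/2}n\big)\Big).\label{flux}
\end{gather}

We claim next that
\begin{equation}\label{radiate}
|u_0(1)|+|u_0'(1)|\ge\La^{-b-1}n .
\end{equation}
We may suppose that $|u_0(1)|<\La^{-b-1}n$. Call $k\in[1,J]$ resonant if
$|u_k'(1)|<L|u_k(1)|$. Two solutions of the equation of Lemma
\ref{onemode} which lie in $H^1(1,\infty)$ have zero Wronskian. Hence the
non-zero $u_k$ with $k\ge1$ are multiples of $W(kv)$ for a single
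function $W$, and by that lemma at most one $k$ is resonant.

For the other $k\in[1,J]$, \eqref{low} gives
$|u_k(1)|\le C\La^{-b-1}n$. There must then be a resonant $k$, and
\[
\|\varphi-u_k(1)e_k\|_{L^2}\le C\La^{-b-3/4}n .
\]
As $k\le\sqrt\La$, the hypothesis \eqref{hyp} implies that
$|\int\psi\varphi|\ge c\La^{-b/2}n$. Moreover $|E|>1$, since otherwise
\eqref{evan} would give $|u_k'(1)|\ge|t|^{-1}|u_k(1)|$ and $k$ would not
be resonant. Finally $(\La|t|)^{1/2}\le\La^{-b-1}$, so \eqref{flux} shows
that $|u_0'(1)|\ge c\La^{-b/2}n$. This proves \eqref{radiate}.

For $k\le J$, the Cauchy data of $u_k$ at $v=1$ are $O(\La n)$. By
Gronwall's inequality, the Cauchy data of solutions of \eqref{ode} change
by a factor at most $e^{C\La/|t|}$ on $[1,\sqrt\La]$. For $k\ge1$, the
norm of $u_k$ on $[\sqrt\La,\infty)$ is controlled by \eqref{evan}.
Together with \eqref{high}, this gives
$\|u\|_{L^2(S)}\le e^{C\La/|t|}n$. Now \eqref{obs} follows from
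\eqref{radiate} and from Gronwall's inequality for $u_0$ on $[1,2]$.

To conclude, let $u\in\V_N$ and $\tilde u\in\V_D$ be eigenfunctions for
$\la$ and $\la'$, of norm one in $L^2(S)$. Then $u_0'(2)=0$ and
$\tilde u_0(2)=0$. For all $w\in\V_N$, integration by parts in the zero
mode gives
\[
\tilde q_t(\tilde u,w)-\la'\tilde m_t(\tilde u,w)
=\tilde u_0'(2)\overline{w_0(2)} .
\]
We take $w=\bar u$ and use that the associated bilinear forms are
symmetric. This leads to
\[
(\la-\la')\,\tilde m_t(\tilde u,\bar u)=\tilde u_0'(2)\,u_0(2).
\]
Applying \eqref{obs} to $u$ and to $\tilde u$, we obtain
$|\la-\la'|\ge e^{-C\La/|t|}\ge e^{-|t|^{-2}}$. \qed

\section{Barrier construction and proof of the main results}

We now transport Proposition \ref{thin} to real values of $t$ which are
not small. Multiple eigenvalues and crossings need no separate treatment,
since we integrate over the whole curve $\{f_N=0\}$.

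\begin{prop}\label{integral}
Assume \eqref{hyp}. Let $\nu$ be a probability measure with compact
support in $I_\psi$ such that
$\sup_{t'}\int\log^+(1/|t-t'|)\,d\nu(t)<\infty$. Then there is $C>0$ such
that, for all large $\La$,
\[
\int\log\frac1{d_\La(t)}\,d\nu(t)\le C\La^{96b+272}.
\]
\end{prop}
\textsl{Proof}: choose $t_0\in I_\psi$ to the right of the support of
$\nu$, take $B$ as in Lemma \ref{sector}, and set $\tau_0:=t_0e^{Bt_0}$.
Constants may now depend on $\nu$. We use the coordinate
\[
\zeta:=\tau^{-4}-\tau_0^{-4}.
\]
If $\re\zeta>0$, then $\tau=(\zeta+\tau_0^{-4})^{-1/4}$ satisfies
$|\arg\tau|<\frac\pi8$ and $|\tau|<\tau_0$. Solving $te^{Bt}=\tau$ with
the principal branch of Lambert's function, we obtain a holomorphic map
$\zeta\mapsto t$ from $\{\re\zeta>0\}$ into $\mathcal U$. It sends
$(0,\infty)$ onto $(0,t_0)$, and we regard $\nu$ as a measure in the
variable $\zeta$.

Let $\Sigma$ be the normalization of the analytic curve
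$\{(\zeta,z);\ \re\zeta>0,\ f_N(t,z)=0\}$. It is a Riemann surface,
possibly disconnected, on which $\zeta$ and $z$ are holomorphic. As
$f_N(t,0)=1$, the function $\zeta$ is not constant on any component. By
\eqref{argz}, we have $|\arg(\tau^{-2}z)|\le4|\arg\tau|<\frac\pi2$ on
$\Sigma$, and so
\begin{equation}\label{key}
\re(\tau^{-2}z)\ge|\tau^2z|\,\re\tau^{-4}\quad\text{on }\Sigma .
\end{equation}

For a measure $\mu$ on the right half-plane, denote its Green potential
by
\[
G_\mu(\zeta):=\int\log\Big|\frac{\zeta+\bar\omega}{\zeta-\omega}\Big|
d\mu(\omega)
=\frac12\int\log\Big(1+\frac{4\re\zeta\re\omega}{|\zeta-\omega|^2}\Big)
d\mu(\omega).
\]
Put $\rho:=\La^{24b+68}$. Let $\mu$ be the image under
$\omega\mapsto\rho\omega$ of a fixed smooth probability measure supported
in $\{|\omega-e^{-i\pi/4}|\le\frac1{10}\}$. By scaling,
\begin{equation}\label{green}
\rho G_\mu(\zeta)\le\frac{C\re\zeta}{1+|\zeta|^2/\rho^2},\qquad
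\rho G_\mu(\zeta)\ge c\re\zeta\quad\text{if }|\zeta|\le\rho .
\end{equation}
Let $\nu_\epsilon$ be mollifications of $\nu$, all supported in a fixed
compact subset $\mathcal K$ of the half-plane. By the assumption on
$\nu$, we have $0\le G_{\nu_\epsilon}\le C$ uniformly in $\epsilon$. The
barrier is the smooth function on $\Sigma$
\[
h:=M\rho\,G_\mu(\zeta)-G_{\nu_\epsilon}(\zeta)-\re\tau^{-4}
-\La^{-1}\re(\tau^{-2}z).
\]
By \eqref{green}, we can fix $M$, independent of $\La$ and $\epsilon$,
such that
\begin{equation}\label{pos}
h\ge1\quad\text{when }\zeta\in\mathcal K\text{ and }|z|<2\La .
\end{equation}
At a point where $h\ge0$, \eqref{key} and \eqref{green} give
\[
\big(1+\La^{-1}|\tau^2z|\big)\big(\re\zeta+\tau_0^{-4}\big)
\le\frac{C\re\zeta}{1+|\zeta|^2/\rho^2}.
\]
On $\{h\ge0\}$ we thus have
\begin{equation}\label{supp}
\re\zeta\ge c,\qquad|\zeta|\le C\rho,\qquad|\tau^2z|\le C\La,\qquad
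|z|\le\Gamma:=C\La\rho^{1/2}.
\end{equation}
In particular $\{h\ge0\}$ is a compact subset of $\Sigma$.

Let $\Theta$ be a smooth convex function on $\mathbb R$ with $\Theta=0$
on $(-\infty,0]$ and $\Theta'=1$ on $[1,\infty)$. For $0<\eta\le1$ set
\[
U:=\tfrac12\log\big(|f_D(t,z)|^2+\eta\big)-(C_1+1)\Gamma^2 .
\]
This function is smooth and subharmonic on $\Sigma$, and $U\le0$ on
$\{h\ge0\}$ by \eqref{detbound}. Write $dd^c$ for the conformally
invariant Laplacian on $\Sigma$. The function $\Theta(h)$ has compact
support, and $dd^c\Theta(h)\ge\Theta'(h)\,dd^ch$. Green's formula gives
\[
0\le\int_\Sigma\Theta(h)\,dd^cU=\int_\Sigma U\,dd^c\Theta(h)
\le\int_\Sigma U\,\Theta'(h)\,dd^ch .
\]
The last two terms of $h$ are harmonic. So $dd^ch$ is a positive multiple
of the pull-back of $\nu_\epsilon-M\rho\mu$ by $\zeta$. Let $\Phi(\zeta)$
be the sum of the non-negative numbers $-U\Theta'(h)$ over the points of
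$\Sigma$ above $\zeta$. We have shown that
\begin{equation}\label{balance}
\int\Phi\,d\nu_\epsilon\le M\rho\int\Phi\,d\mu .
\end{equation}

Consider the right-hand side. On the support of $\mu$ we have
$|\tau|\asymp\rho^{-1/4}$ and $t=\tau(1+O(\tau))$, while $\arg\tau$ lies
within $0.03$ of $\frac\pi{16}$. Since $\rho^{-1/4}=\La^{-6b-17}$, the
conditions \eqref{good} hold with $\La^2$ in place of $\La$. At the
points which contribute to $\Phi$, \eqref{supp} gives
$|t^2z|\le C\La$. Proposition \ref{thin}, applied with $\La^2$, then
shows that
\[
\delta(t,z)\ge e^{-|t|^{-2}}\ge e^{-C\Gamma}.
\]
By \eqref{detbound}, $-U\le C\Gamma^3$ at these points. For almost every
$\zeta$ there are at most $C\Gamma^2$ of them. The right-hand side of
\eqref{balance} is therefore at most
$C\rho\Gamma^5\le C\La^5\rho^{7/2}\le C\rho^4$.

For the left-hand side, let $\Psi(\zeta)$ be the maximum of $-U$ over the
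zeros of $f_N(t,\cdot)$ in $\{|z|<2\La\}$, and let $\Psi(\zeta)=0$ if
there is no such zero. The function $\Psi$ is non-negative and does not
depend on $\epsilon$. It is lower semicontinuous by Hurwitz's theorem,
and $\Psi\le\Phi$ on $\mathcal K$ by \eqref{pos}. Letting
$\epsilon\to0$, we get $\int\Psi\,d\nu\le C\rho^4$.

For real $t$, there is a zero $z\in[1,\La+1]$ of $f_N(t,\cdot)$ with
$\delta(t,z)=d_\La(t)$. The upper bound in \eqref{detbound} then gives
\[
\Psi\ge-\tfrac12\log\big(d_\La(t)^2+\eta\big).
\]
We let $\eta\to0$ and conclude by monotone convergence, since
$\rho^4=\La^{96b+272}$. \qed

\medskip
\textsl{Proof of Theorem \ref{main}}: consider the Borel set
\[
\mathcal N:=\Big\{t\in I_\psi;\ \sum_{\La=1}^\infty\La^{-96b-274}
\log\frac1{d_\La(t)}=\infty\Big\}.
\]
Since $d_\La$ is non-increasing in $\La$, Proposition \ref{integral}
shows that $\nu(\mathcal N)=0$ for every measure $\nu$ satisfying its
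assumptions. If $\mathcal N$ had positive capacity, it would contain a
compact set of positive capacity. The equilibrium measure of that set
satisfies these assumptions by Frostman's theorem (see
\cite[Ch.~3]{R}), which is a contradiction. So $\mathcal N$ has capacity
zero.

For $t\notin\mathcal N$ we have
$d_\La(t)\ge\exp(-C\La^{96b+274})$ for all $\La\ge1$, with $C$ depending
on $t$. As $96b+274\le A/2$, Proposition \ref{reduction} applies. \qed

\medskip
\textsl{Proof of Theorem \ref{poly}}: after a horizontal translation, the
triangle in (i) is $X_t(\psi)$ with $\psi(\xi)=(\xi+\alpha)^2$. We
compute
\[
(k\pi)^2\int_0^1\psi(\xi)\cos(k\pi\xi)\,d\xi=
\begin{cases}2&\text{if $k$ is even,}\\
-2(1+2\alpha)&\text{if $k$ is odd.}\end{cases}
\]
Thus \eqref{hyp} holds with $b=2$ when $\alpha\ne-\frac12$. The statement
for almost every triangle follows from Fubini's theorem, as below.

For (ii), place the ideal vertex at infinity and the leftmost finite
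vertex at $(0,1)$. Let $t\xi_i$ be the abscissae of the finite vertices,
with $0=\xi_0<\dots<\xi_N=1$. Along each bounded side, $x^2+y^2$ is an
affine function of $x$. The polygon is therefore $X_t(\psi)$ with
\[
\psi(\xi)=\xi^2+\sum_{i=0}^{N-1}a_i(\xi-\xi_i)_+,
\]
and $(t,\xi_1,\dots,\xi_{N-1},a_0,\dots,a_{N-1})$ are smooth coordinates
on the space of polygons. Here
\[
(k\pi)^2\int_0^1\psi(\xi)\cos(k\pi\xi)\,d\xi
=2(-1)^k+\sum_{i=0}^{N-1}a_i\big((-1)^k-\cos k\pi\xi_i\big).
\]
Fix the $\xi_i$. The right-hand side is an affine function of $a$, of
modulus $2$ at $a=0$, so it is non-zero almost everywhere. If its modulus
is less than $1$ somewhere in the ball $|a|\le r$, then its gradient has
norm at least $1/r$. The part of that ball where its modulus is less than
$k^{-2}$ thus has measure $O_r(k^{-2})$. By the Borel--Cantelli lemma,
\eqref{hyp} holds with $b=4$ for almost every $a$.

On a bounded set of parameters, one constant $c_0$ serves for the
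normalization of Section 2. The eigenvalues of the truncated operators
depend continuously on the polygon, so the condition defining
$\mathcal N$ is Borel in all the parameters jointly. Fubini's theorem and
the proof of Theorem \ref{main} complete the argument. \qed

\begin{thebibliography}{99}
\bibitem{Bo} Y. Bonthonneau, \textsl{Resonance-free regions for
negatively curved manifolds with cusps}, Amer. J. Math. \textbf{140}
(2018); arXiv:1505.02600.
\bibitem{Bu} N. Burq, \textsl{D\'ecroissance de l'\'energie locale de
l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de
r\'esonance au voisinage du r\'eel}, Acta Math. \textbf{180} (1998),
1--29.
\bibitem{CV} F. Cardoso, G. Vodev, \textsl{Uniform estimates of the
resolvent of the Laplace--Beltrami operator on infinite volume Riemannian
manifolds II}, Ann. Henri Poincar\'e \textbf{3} (2002), 673--691.
\bibitem{CdV} Y. Colin de Verdi\`ere, \textsl{Pseudo-laplaciens II},
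Ann. Inst. Fourier \textbf{33} (1983), 87--113.
\bibitem{GS} M. Goldstein, W. Schlag, \textsl{Fine properties of the
integrated density of states and a quantitative separation property of
the Dirichlet eigenvalues}, Geom. Funct. Anal. \textbf{18} (2008),
755--869.
\bibitem{G} C. Guillarmou, \textsl{Absence of resonance near the critical
line on asymptotically hyperbolic spaces}, Asymptot. Anal. \textbf{42}
(2005); arXiv:math/0406496.
\bibitem{HJ} L. Hillairet, C. Judge, \textsl{Hyperbolic triangles without
embedded eigenvalues}, Ann. of Math. \textbf{187} (2018), 301--377.
\bibitem{J} C. Judge, \textsl{On the existence of Maass cusp forms on
hyperbolic surfaces with cone points}, J. Amer. Math. Soc. \textbf{8}
(1995), 715--759.
\bibitem{LP} P. Lax, R. Phillips, \textsl{Scattering theory for
automorphic functions}, Ann. of Math. Studies \textbf{87}, Princeton,
1976.
\bibitem{PS1} R. Phillips, P. Sarnak, \textsl{On cusp forms for co-finite
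subgroups of $PSL(2,\mathbb R)$}, Invent. Math. \textbf{80} (1985),
339--364.
\bibitem{PS2} R. Phillips, P. Sarnak, \textsl{Automorphic spectrum and
Fermi's golden rule}, J. Anal. Math. \textbf{59} (1992), 179--187.
\bibitem{R} T. Ransford, \textsl{Potential theory in the complex plane},
Cambridge University Press, 1995.
\bibitem{Se} A. Selberg, \textsl{Harmonic analysis}, in Collected Papers,
Vol. I, Springer, 1989.
\bibitem{Si} B. Simon, \textsl{Trace ideals and their applications},
2nd ed., Amer. Math. Soc., 2005.
\bibitem{V} G. Vodev, \textsl{Exponential bounds of the resolvent for a
class of noncompactly supported perturbations of the Laplacian}, Math.
Res. Lett. \textbf{7} (2000), 287--298.
\bibitem{W} S. Wolpert, \textsl{Disappearance of cusp forms in special
families}, Ann. of Math. \textbf{139} (1994), 239--291.
\end{thebibliography}

\end{document}
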